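\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\eps{\varepsilon}
\newcommand\ff{\mathfrak f}
\newcommand\dd{\,\mathrm d}

\begin{document}

\title{The Total Number of Real Zeroes of Half-integral Weight Hecke Cusp Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the zeroes of Hecke cusp forms in the Kohnen plus subspace on the geodesics $\Re(z)=-1/2$ and $\Re(z)=0$, with no restriction on the height. For all but an arbitrarily small proportion of the forms of weight about $K$, the number of these ``real'' zeroes has order exactly $\sqrt K\log K$, as the random model of Ghosh and Sarnak suggests. The lower bound is also proved in individual weights, with $O(K^\vartheta)$ exceptional weights for any $\vartheta>0$. Finally, we show that high in the cusp at most half of the zeroes of almost every form are real, so the direct analogue of the Ghosh--Sarnak conjecture is false. The main ingredient is an estimate for products of four Fourier coefficients, obtained by counting pairs of closed geodesics.
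\end{abstract}

\maketitle

\section{Introduction}

\noindent The zeroes of Hecke cusp forms for $\mathrm{SL}_2(\Z)$ equidistribute as the weight $k$ grows, by work of Rudnick \cite{Ru} and Holowinsky--Soundararajan \cite{HS}. Ghosh and Sarnak \cite{GS} asked how many of them are \emph{real}, that is, lie on the geodesics of symmetry, and made two predictions. First, almost all zeroes of height $\gg\sqrt{k\log k}$ should be real. Second, the total number of real zeroes should have order $\sqrt k\log k$, so that most of them lie below the height $\sqrt k$. Lower bounds high in the cusp were proved in \cite{GS,Ma,LMR}.

In half-integral weight, Lester and Radziwi{\l\l} \cite{LR1} proved equidistribution under GRH, and the study of real zeroes was begun by J\"a\"asaari \cite{J1}, whose notation we follow. Let $B^+_{k+\frac12}$ be a Hecke eigenbasis, with real Fourier coefficients, of the Kohnen plus subspace $S^+_{k+\frac12}(4)$, and put
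\[\mathcal S_K:=\bigcup_{K\le k\le 2K}B^+_{k+\frac12},\qquad \delta_1:=\{\Re(z)=-\tfrac12\},\qquad\delta_2:=\{\Re(z)=0\}.\]
Let $\mathcal F$ be the fundamental domain for $\Gamma_0(4)$ used in \cite{J1}. It contains the part of $\delta_1$ above the height $1/(2\sqrt3)$, and all of $\delta_2$ between the cusps $0$ and $\infty$. Set $\mathcal F_Y:=\{z\in\mathcal F:\Im(z)\ge Y\}$. We write $N_j(g;Y)$ for the number of distinct zeroes of $g$ on $\delta_j\cap\mathcal F_Y$, and $N_j^*(g;Y)$ for their number with multiplicity. We omit $Y$ when $Y=0$.

The main theorem of \cite{J1} gives $N_j(g;Y)\gg (K/Y)(\log K)^{-23/2}$ for $\gg K^2(\log K)^{-3/2-\eps}$ of the $\asymp K^2$ forms in $\mathcal S_K$, provided that $\sqrt{K\log K}\le Y\le K^{1-\delta}$. The sequel \cite{J2} improves this to $N_j(g;Y)\gg K/Y$ for a positive proportion of the forms, in the same range. Thus these works produce at best $\gg\sqrt{K/\log K}$ real zeroes. Our first result gains a factor $(\log K)^{3/2}$ and shows that nothing more can be gained.

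\begin{theorem}\label{total}
Let $\kappa>0$ be fixed, $j\in\{1,2\}$, and $K$ be large. Then at least $(1-\kappa)\#\mathcal S_K$ of the forms $g\in\mathcal S_K$ satisfy
\[\sqrt K\log K\ll_\kappa N_j(g)\le N_j^*(g)\ll_\kappa\sqrt K\log K.\]
\end{theorem}

\noindent We can also say at which heights these zeroes lie.

\begin{theorem}\label{heights}
Let $\kappa,j,K$ be as above and $1\le Y\le\sqrt K(\log K)^{-3}$. Then at least $(1-\kappa)\#\mathcal S_K$ of the forms $g\in\mathcal S_K$ satisfy
\[\sqrt K\log\frac{\sqrt K}Y\ll_\kappa N_j(g;Y)\le N_j^*(g;Y)\ll_\kappa\sqrt K\Big(\log\frac{\sqrt K}Y+(\log K)^{5/6}\Big).\]
\end{theorem}

\noindent The arguments of \cite{J1,J2} need an average over the weight. For the lower bound we remove this average, apart from a very sparse set of weights.

\begin{theorem}\label{single}
Let $\kappa,\vartheta>0$ be fixed and $j\in\{1,2\}$. For all but $O_{\kappa,\vartheta}(K^\vartheta)$ integers $k\in[K,2K]$, at least $(1-\kappa)\#B^+_{k+\frac12}$ of the forms $g\in B^+_{k+\frac12}$ satisfy $N_j(g)\gg_{\kappa,\vartheta}\sqrt k\log k$.
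\end{theorem}

\noindent So the second prediction of Ghosh and Sarnak carries over to half-integral weight. It was expected in \cite{J1} that the first one does too. This is not the case.

\begin{theorem}\label{half}
Fix $\delta>0$. For all but $o(K^2)$ of the forms $g\in\mathcal S_K$ the following holds uniformly for $\sqrt{K\log K}\le Y\le K^{1-\delta}$. If $g$ has weight $k+\frac12$, then it has $(1+o(1))k/(4\pi Y)$ inequivalent zeroes in $\mathcal F_Y$, counted with multiplicity, while
\[N_1^*(g;Y)+N_2^*(g;Y)\le\Big(\frac12+o(1)\Big)\frac k{4\pi Y}.\]
\end{theorem}

\section{The Strategy}

\noindent Put $\nu:=k-\frac12$ and write $g(z)=\sum_nc_g(n)n^{\nu/2}e(nz)$. Let $f$ be the Shimura lift of $g$, with Hecke eigenvalues $\lambda_f(\ell)$. By the Kohnen--Zagier formula \cite{KZ} we may, and always do, scale $g$ so that
\begin{equation}\label{KZ}
c_g(|d|)^2=L(\tfrac12,f\otimes\chi_d)
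\end{equation}
for all fundamental discriminants $d$ with $(-1)^kd>0$. With $\omega_g:=2\pi^2/((2k-1)L(1,\mathrm{sym}^2f))$, define
\[\E^{(k)}F:=\sum_{g\in B^+_{k+1/2}}\omega_gF(g),\qquad \E F:=\frac1K\sum_{K\le k\le2K}\E^{(k)}F,\qquad \E_XF:=\frac1X\int_X^{2X}\E F(\cdot,x)\dd x.\]
We define $\E^{(k)}_X$ likewise, and write $\PP^{(k)},\PP,\PP_X,\PP_X^{(k)}$ for the corresponding measures. All have mass $1+o(1)$.

At the height $\nu/(4\pi x)$, with $x\asymp X$, the form $g$ is essentially a sum over the indices $n$ within
\[H:=X/\sqrt K\]
of $x$. In \cite{J1,J2} one has $H<1$, and real zeroes come from sign changes of single coefficients. We need $H$ to be as large as $\sqrt K$. The fourth moment of such a sum contains products of four distinct coefficients, whose signs are not seen by \eqref{KZ}. The following estimate deals with them. Let $s(n)$ be the largest integer whose square divides $n$, and put $\mathcal I_Z:=\{n\in[X/2,4X]:s(n)\le Z\}$.

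\begin{prop}\label{off}
Let $\sqrt K\le X\le K$, $1\le h\le L\le X$, $h\le\sqrt X$, $1\le Z\le\sqrt L$ and $hZ\le X^{4/5}$. Suppose that the coefficients $a=a_x(m,n;k)$ are smooth in the real variable $k\in[K,2K]$, and that for every $A$
\[|a|+K|\partial_ka|\ll_A\Big(1+\frac{|m-x|}L+\frac{|m-n|}h\Big)^{-A}.\]
Put $\Lambda:=(\log X)^2$ if $h\ge X^{2/5}$, and $\Lambda:=X^\eps$ otherwise. Then
\[\E_X\Big|\sum_{m,n\in\mathcal I_Z,\ m\ne n}a_x(m,n;k)c_g(m)c_g(n)\Big|^2\ll hL\Big(Z^\eps+\Lambda\frac{hL}X\Big).\]
\end{prop}

\noindent Kohnen's formula \cite{K2} expresses $c_g(m)c_g(n)$ through periods of $f$ over closed geodesics, and the sum over $f$ becomes a sum over pairs of quadratic forms. Identities of this type go back to Gross, Kohnen and Zagier \cite{GKZ}, and Bir\'o \cite{Bi} has proved one for four coefficients of Maass forms of weight $1/2$. The average over $k$ retains only pairs of geodesics which nearly coincide. In the compact part of $\mathcal F$, where $X\asymp K$, such pairs contribute about as much as the diagonal, and they must be counted with a loss of at most $(\log K)^2$.

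The terms with $m=n$ are non-negative, so it suffices to bound some of them from below. Let $S_g(x,L)$ be the sum of $c_g(8d)^2$ over odd squarefree $d$ with $x<8d\le x+L$. Let $\beta(\ell):=\prod_{p\mid\ell}p/(p+1)$ if $\ell$ is an odd square and $\beta(\ell):=0$ otherwise, and put
\[C_g:=\frac1{\pi^2}\sum_{\ell\le K^{3/2}}\frac{\lambda_f(\ell)\beta(\ell)}{\sqrt\ell}.\]

\begin{prop}\label{diag}
Fix $\delta>0$. For $K^\delta\le X\le K$ and $\max(1,H)\le L\le X$ we have
\[\E_X\big|L^{-1}S_g(x,L)-C_g\big|^2\ll L^{-3/5}\log K.\]
Moreover, for each $\kappa>0$ there is $\eta>0$ such that $\PP(C_g<\eta)<\kappa$ for all large $K$.
\end{prop}

\noindent For the lower bounds we compare short averages of $g$ and $|g|$ along the geodesic, a device applied to Fourier coefficients in \cite{MR,LR2,J1}. For the upper bounds we show that $g$ is rarely small on an entire disc centred on the geodesic, and apply Jensen's formula at every scale. For Theorem \ref{single} we apply the large sieve to the angles at which the closed geodesics meet. Theorem \ref{half} comes from Descartes' rule of signs and the gaps in the Fourier expansion of $g$.

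\subsection{Possible extensions}
The model of \cite[Section 6]{GS} suggests an asymptotic formula for $N_j(g)$. We do not prove one, and our constants depend on $\kappa$. We also do not remove the exceptional weights from Theorem \ref{single}, nor determine the order of $N_j(g;Y)$ when $Y$ is very close to $\sqrt K$.

\subsection{Organisation of the article}
Sections 3--5 contain notation, standard tools and the passage to Fourier coefficients. Section 6 treats products of four coefficients, and the two propositions are proved in Sections 7 and 8. The theorems are deduced in Sections 9--11.

\section{Notations}

\noindent We write $e(x):=e^{2\pi ix}$ and $\widehat\phi(y):=\int\phi(x)e(-xy)\dd x$. The divisor function is $\tau$, the Kronecker symbol is $\chi_D$, and $k\sim K$ means $K\le k\le2K$. The exponent $\eps>0$ is arbitrarily small and may change from line to line, and $A$ is arbitrarily large. Implied constants may depend on $\eps$, $A$ and $\delta$. We fix a smooth function $W\ge0$, supported in $[1/2,3]$ and equal to $1$ on $[1,2]$.

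\section{Preliminaries}

\subsection{Half-integral weight forms}
The coefficient $c_g(n)$ vanishes unless $(-1)^kn\equiv0,1\pmod4$, in which case we call $n$ \emph{admissible}. Then $(-1)^kn=dr^2$ with $d$ a fundamental discriminant (possibly $1$), and by \cite[(2)]{KZ}
\begin{equation}\label{Shimura}
c_g(|d|r^2)=c_g(|d|)\sum_{v\mid r}\frac{\mu(v)\chi_d(v)}{\sqrt v}\lambda_f\Big(\frac rv\Big).
\end{equation}
Deligne's bound and the convexity bound in \eqref{KZ} give
\begin{equation}\label{trivial}
c_g(n)\ll(kn)^{1/3}.
\end{equation}
By \cite[Proposition 2]{K1}, the expansion at the cusp $0$ is
\begin{equation}\label{cusp0}
(-2iz)^{-k-1/2}g\Big(\frac{-1}{4z}\Big)=\pm2^{-k}\sum_{4\mid n}c_g(n)n^{\nu/2}e\Big(\frac{nz}4\Big).
\end{equation}

\begin{lemma}\label{Bessel}
For any complex $a_n$ we have $\E^{(k)}|\sum_{n\le4k}a_nc_g(n)|^2\ll\sum|a_n|^2$.
\end{lemma}

\begin{proof}
The Kohnen--Zagier formula shows that our scaling gives $\|g\|^2\asymp\Gamma(\nu)(4\pi)^{-\nu}\omega_g^{-1}$; see \cite[Section 5.1]{J1}. The strip $0\le\Re(z)<1$, $y\ge1/100$ meets each $\Gamma_0(4)$-orbit in $O(1)$ points. Integrate $y^{k+1/2}|\sum_gb_gg|^2$ over it against hyperbolic measure. Since $\int_{4\pi n/100}^\infty t^{\nu-1}e^{-t}\dd t\gg\Gamma(\nu)$ for $n\le4k$, Parseval's identity and orthogonality give $\sum_{n\le4k}|\sum_gb_gc_g(n)|^2\ll\sum_g|b_g|^2/\omega_g$. The lemma is the dual inequality.
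\end{proof}

\subsection{Tools from the theory of automorphic forms}
Petersson's formula states that
\begin{equation}\label{Petersson}
\E^{(k)}\lambda_f(\ell)\lambda_f(\ell')=1_{\ell=\ell'}+2\pi(-1)^k\sum_{c\ge1}\frac{S(\ell,\ell';c)}cJ_{2k-1}\Big(\frac{4\pi\sqrt{\ell\ell'}}c\Big).
\end{equation}
The sum over $c$ is $O(e^{-k})$ when $\ell\ell'\le k^{2-\eps}$.

\begin{lemma}\label{sieve}
We have $\E|\sum_{\ell\le N}a_\ell\lambda_f(\ell)|^2\ll N^\eps(1+N/K^2)\sum|a_\ell|^2$. If $N\le K^{19/10}$, the factor $N^\eps$ may be omitted.
\end{lemma}

\begin{proof}
The first claim follows from \cite[Theorem 2]{DI} by a dyadic decomposition. For the second, by \eqref{Petersson} it suffices to have $\sum_k(-1)^kW(k/K)J_{2k-1}(x)\ll x^2K^{-A}$ for $x\le13K^{19/10}$ (compare \cite[Section 8]{ILS}). This is clear for $x\le1$. Otherwise insert $J_n(x)=\int_{-1/2}^{1/2}e(n\theta)e^{-ix\sin2\pi\theta}\dd\theta$ and apply Poisson summation in $k$. This localises the integral to $\theta=\pm\frac14+u$ with $|u|\le K^{-0.99}$. As $xu^2\ll K^{-0.08}$, we may expand in powers of $u$, and every moment of $\widehat W$ vanishes.
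\end{proof}

\noindent The moment estimates of Lau and Wu \cite[Section 6]{LW} include $\E^{(k)}L(1,\mathrm{sym}^2f)^2\ll1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{weights}
\#\mathcal A\ll k\,\PP^{(k)}(\mathcal A)^{1/2}\quad(\mathcal A\subset B^+_{k+\frac12}),\qquad\#\mathcal A\ll K^2\,\PP(\mathcal A)^{1/2}\quad(\mathcal A\subset\mathcal S_K).
\end{equation}
It is therefore enough to prove the theorems with harmonic weights.

For $(-1)^kd>0$ the approximate functional equation \cite[Theorem 5.3]{IK} reads
\begin{equation}\label{AFE}
L(\tfrac12,f\otimes\chi_d)=2\sum_{\ell\ge1}\frac{\lambda_f(\ell)\chi_d(\ell)}{\sqrt\ell}V_k\Big(\frac\ell{|d|}\Big),\qquad V_k(\xi):=\frac1{2\pi i}\int_{(1)}\frac{\Gamma(k+s)}{\Gamma(k)}\frac{e^{s^2}}{(2\pi\xi)^s}\frac{\mathrm ds}s.
\end{equation}
Moving the contour to $\Re(s)=\pm A$ shows that, for real $k\in[K,2K]$, $\xi\neq K$ and $i,j\in\{0,1\}$,
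\begin{equation}\label{V}
(K\partial_k)^i(\xi\partial_\xi)^j\big(V_k(\xi)-1_{\xi<K}\big)\ll\min(\xi/K,K/\xi)^A.
\end{equation}

\subsection{Other tools}
Burgess's bound $\sum_{n\le N}\chi(n)\ll N^{1/2}q^{3/16+\eps}$, valid for any non-principal $\chi$ modulo $q$ (see \cite[Chapter 12]{IK}), gives
\begin{equation}\label{Burgess}
\sum_{N<n\le N'}\frac{\chi(n)}n\ll N^{-1/2}q^{3/16+\eps}.
\end{equation}
Heath-Brown's large sieve \cite[Theorem 1]{HB} states that, with $\ell$ and $d$ odd and squarefree,
\begin{equation}\label{HB}
\sum_{\ell\le N}\Big|\sum_{d\le M}a_d\Big(\frac d\ell\Big)\Big|^2\ll(MN)^\eps(M+N)\sum|a_d|^2.
\end{equation}
If $\phi'''\asymp\lambda$ on an interval of length $V\ge1$, then by \cite[Theorem 5.11]{Ti} the sum over that interval satisfies
\begin{equation}\label{vdC}
\sum_ve(\phi(v))\ll V\lambda^{1/6}+V^{1/2}\lambda^{-1/6}.
\end{equation}
We remove a smooth dependence on $k\in[K,2K]$ by means of
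\begin{equation}\label{Sobolev}
|F(k)|^2\le2|F(K)|^2+2K\int_K^{2K}|F'(t)|^2\dd t.
\end{equation}

\section{Reduction to the study of Fourier coefficients}

\noindent Let $\psi(n)$ be one of $1$, $(-1)^n$ and $1_{4\mid n}$, and put $g_\psi(z):=\sum\psi(n)c_g(n)n^{\nu/2}e(nz)$. For the first two choices the zeroes of $g_\psi(iy)$ are those of $g$ on $\delta_2$ and $\delta_1$. For the third, \eqref{cusp0} matches the zeroes with $y\ge1/4$ with those of $g$ on $\delta_2$ of height at most $1/4$. So we only need to study $g_\psi(iy)$ for $y\ge1/4$. In all three cases $\psi(8d)=1$.

Let $\sqrt K\le X\le K$ and recall that $H=X/\sqrt K$. With $\Phi(t):=t-1-\log t$ and $w_u(n):=\exp(-\frac\nu2\Phi(n/u))$, set
\begin{equation}\label{G}
G(\xi,u):=\frac1{\sqrt H}\Big(\frac eu\Big)^{\nu/2}g_\psi\Big(\xi+\frac{i\nu}{4\pi u}\Big)=\frac1{\sqrt H}\sum_n\psi(n)c_g(n)w_u(n)e(n\xi).
\end{equation}
Suppose that $u\in[3X/4,3X]$. By \eqref{trivial}, the terms with $n\notin[X/2,4X]$ contribute $O(e^{-cK})$ for some $c>0$. For the other terms $\Phi(n/u)\asymp(n-u)^2/X^2$, whence
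\begin{equation}\label{w}
w_u(n)+K|\partial_kw_u(n)|\ll e^{-c(n-u)^2/H^2},\qquad w_u(n)\gg1\ \text{ if }|n-u|\le H.
\end{equation}
Given $1\le Z\le X$, let $G^\flat$ be the part of \eqref{G} with $n\in\mathcal I_Z$, and let $G^\sharp:=G-G^\flat$. Only $O(X/Z)$ integers $n\le4X$ have $s(n)>Z$. Hence Lemma \ref{Bessel} and \eqref{w} give, uniformly in $\xi$ and $k\sim K$,
\begin{equation}\label{second}
\E^{(k)}|G(\xi,u)|^2\ll1,\qquad\frac1X\int_X^{3X}\E^{(k)}|G^\sharp(\xi,u)|^2\dd u\ll\frac1Z.
\end{equation}

\section{Products of four Fourier coefficients}

\noindent Let $\Gamma=\mathrm{PSL}_2(\Z)$. For an integral quadratic form $Q=[a,b,c]$ of discriminant $D>0$, put $\widetilde Q(z):=Q(z,1)/\sqrt D$. Let $S_Q$ be the geodesic joining the roots of $Q$, and let $C_Q:=\Gamma_Q\backslash S_Q$. If $D$ is not a square then $C_Q$ is closed, and by the class number formula
\begin{equation}\label{class}
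\sum_{Q\bmod\Gamma\text{ primitive}}\mathrm{length}(C_Q)=2\sqrt D\,L(1,\chi_D).
\end{equation}
With $\mathrm ds$ the hyperbolic length, define
\[P_Q(f):=\frac{(2\pi)^k}{(k-1)!}\int_{C_Q}f(z)\widetilde Q(z)^k\dd s.\]
Let $d$ be fundamental with $(-1)^kd>0$, let $n$ be admissible, and let $D=|d|n$. The genus character $\chi_d(Q)$ is $0$ if $(a,b,c,d)>1$. Otherwise it is the value of $\chi_d$ at any integer prime to $d$ represented by $Q$. Thus $\chi_d(-Q)=(-1)^k\chi_d(Q)$. In the scaling \eqref{KZ}, Kohnen's formula \cite[Theorem 3]{K2} becomes
\begin{equation}\label{Kohnen}
c_g(|d|)c_g(n)=\pm D^{-1/4}\sum_{Q\bmod\Gamma,\ \mathrm{disc}\,Q=D}\chi_d(Q)P_Q(f),
\end{equation}
with a sign depending only on $k$.

Take a second set of data $d',n',D'$. For a pair $Q,Q'$ of discriminants $D,D'$ put $t:=bb'-2ac'-2a'c$ and $\Delta:=t^2-DD'$. Then $\Delta=0$ exactly when $Q$ and $Q'$ have a common root. Summing over $\Gamma$-classes of pairs, define
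\begin{align*}
\mathcal M&:=2(DD')^{-1/4}\sum_{Q'\in\R_{>0}Q}\chi_d(Q)\chi_{d'}(Q')\,\mathrm{length}(C_Q),\\
\mathcal E_k&:=(DD')^{-1/4}\sum_{\Delta\ne0}\chi_d(Q)\chi_{d'}(Q')I_k(Q,Q'),\qquad I_k(Q,Q'):=\int_{S_Q}\Big(\frac{\widetilde Q(z)}{\widetilde Q'(z)}\Big)^k\dd s.
\end{align*}

\begin{lemma}\label{integral}
Suppose that $\Delta\ne0$, and put $b_0:=t/\sqrt{DD'}$ and $\sigma:=|b_0^2-1|^{1/2}$.
\begin{enumerate}
\item Summing over $k$ of one parity, $\sum_kW(k/K)I_k\ll K\log(2+\frac1{K\sigma})(1+K\sigma)^{-6}$.
\item If $|b_0|>1$ and $k\sim K$, then $I_k\ll(K\sigma)^{-1/2}(1+K\sigma)^{-6}$.
\item If $b_0=\cos\theta$ with $0<\theta<\pi$, then $I_k=e^{\pm ik\theta}\int_0^\infty(1+w)^{-k}B(w)\dd w$, where the sign and $B$ do not depend on $k$, and $|B(w)|\le2(\sigma w)^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Acting by $\mathrm{SL}_2(\R)$, we may assume that $\widetilde Q=z$ and $\widetilde Q'=a_0z^2+b_0z+c_0$ with $|a_0|=|c_0|=\sigma/2$. Setting $z=ie^u$ gives $I_k=\int_\R\zeta^{-k}\dd u$, where $\zeta=b_0\pm i\sigma\cosh u$ if $|b_0|<1$, and $\zeta=b_0\pm i\sigma\sinh u$ if $|b_0|>1$. In the second case we shift $u$ by $\pm\pi i/2$, in the direction for which $\Re(\zeta)$ keeps the sign of $b_0$. This replaces $\zeta$ by $\mathrm{sgn}(b_0)(|b_0|+\sigma\cosh u)$.

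In both cases we now have $|\zeta|\ge1$ and $|\zeta\pm1|\ge\sigma\cosh u$. Repeated summation by parts gives $\sum_{k\in\Z}W(k/K)(\pm\zeta)^{-k}\ll K(1+K\sigma\cosh u)^{-A}$, and (1) follows on integrating. If $|b_0|>1$, then $|\zeta|^{-k}\ll(1+K\sigma\cosh u)^{-A}$, which gives (2). For (3) we may take the upper sign in $\zeta$, by conjugation. Substituting $v=\sigma(\cosh u-1)$, we get
\[I_k=2\int_0^\infty\frac{(e^{i\theta}+iv)^{-k}}{\sqrt{v(v+2\sigma)}}\dd v.\]
Now rotate the contour inside $\Re(v)>0$ to the ray $v=-ie^{i\theta}w$, $w>0$.
\end{proof}

\noindent Let $h(D,D',t)$ be the number of $\Gamma$-classes of pairs with the given invariants. The next bound is a version of \cite[Proposition 3.4]{ELMV} with the divisor function made explicit. As there, the proof uses the Bruhat--Tits tree.

\begin{lemma}\label{pairs}
Let $\Delta\ne0$, and let $\ff$ be the largest integer with $\ff^2\mid(D,D',t)$. Then $h(D,D',t)\ll\ff^{1+\eps}\tau(|\Delta|)$.
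\end{lemma}

\begin{proof}
The group $\mathrm{PGL}_2(\mathbb Q)$, acting by $Q\mapsto(\det M)^{-1}Q\circ M$, is the special orthogonal group of the discriminant. By Witt's theorem it is transitive on the pairs with the given invariants. Fix one integral pair. For a vertex $v=M\,\mathrm{PGL}_2(\Z_p)$ of the tree at $p$, let $\mathfrak d(v)$ be the least valuation of the six coefficients of the pair transformed by $M$. Then $h(D,D',t)\le2\prod_p\#\{v:\mathfrak d(v)\ge0\}$. The maximum $\rho$ of $\mathfrak d$ satisfies $p^\rho\mid\ff$.

Along any line in the tree the forms are $[p^{-j}a,b,p^jc]$ and $[p^{-j}a',b',p^jc']$, $j\in\Z$, in a suitable basis. So $\mathfrak d$ is concave along lines, with slopes in $\{1,0,-1\}$. In particular the set $\{\mathfrak d=\rho\}$ is connected, and $\mathfrak d$ drops by one at each step away from it. The neighbours of a vertex within this set correspond to common roots in $\mathbb P^1(\mathbb F_p)$ of the two forms divided by $p^\rho$, so there are at most two. Hence the set is a path. If it has length $n$, then $p^n\mid(a,a')$ in some basis in which both forms are integral, and so $p^n\mid\Delta$. The set $\{\mathfrak d\ge0\}$ is the $\rho$-neighbourhood of this path. It has $n+1$ vertices if $\rho=0$, and at most $3(n+1)p^\rho$ in general.
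\end{proof}

\begin{lemma}\label{four}
Let $k$ be large. If $D$ and $D'$ are not squares, then
\[\E^{(k)}c_g(|d|)c_g(n)c_g(|d'|)c_g(n')=\mathcal M+\mathcal E_k.\]
If $|d|=n=|d'|=n'=q>1$, then $\E^{(k)}c_g(q)^4=O(\log kq)+\mathcal E_k$.
\end{lemma}

\begin{proof}
We have the classical identity (compare \cite[Proposition 7]{K2})
\begin{equation}\label{Poincare}
\frac{(2\pi)^k}{(k-1)!}\E^{(k)}\overline{P_{Q'}(f)}f(z)=\sum_{Q''\text{ equivalent to }Q'}\widetilde Q''(z)^{-k}.
\end{equation}
To check the constant, note that $\omega_g=(2k-2)!(4\pi)^{1-2k}\|f\|^{-2}$, and unfold the Bergman kernel
\[\sum_f\frac{f(z)\overline{f(w)}}{\|f\|^2}=\frac{2k-1}{4\pi}\sum_{\gamma\in\Gamma}\Big(\frac{2i}{\gamma z-\overline w}\Big)^{2k}\gamma'(z)^k\]
along $C_{Q'}$, using $\int_0^\infty(\frac{2i}{z+iv})^{2k}(-iv)^k\frac{\mathrm dv}v=\frac{4^k(k-1)!^2}{(2k-1)!}z^{-k}$.

Multiply \eqref{Poincare} by $\widetilde Q^k$, integrate over $C_Q$, unfold, and use \eqref{Kohnen}. For non-square discriminants, two forms with a common root are proportional. This proves the first formula.

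The second is an analogue of Kuznetsov's formula for the second moment (see \cite{BF}). The classes with $\chi_d(Q)\ne0$ are represented by $Q_b=[0,q,-b]$, with $b$ running over the reduced residues modulo $q$. Truncate the geodesic $b/q+iy$ to $1/(q^2V)\le y\le V$, which removes horoballs of the same size at both ends, and let $V\to\infty$. The terms with $\Delta\ne0$ tend to $\mathcal E_k$. Indeed, they converge absolutely, by Lemma \ref{pairs} and the inequality $|\zeta|\ge\sigma\cosh u$.

The forms sharing the root $\infty$ with $Q_b$ are $\pm Q_{b'}$ with $b'\in\Z$. Apply the formula $\sum_j(z+j)^{-k}=\frac{(-2\pi i)^k}{(k-1)!}\sum_{\ell\ge1}\ell^{k-1}e(\ell z)$ and evaluate the Gauss sums over $b$ and $b'$. These forms then contribute
\[2\sum_{(\ell,q)=1}\frac1\ell\int_{2\pi\ell/(q^2V)}^{2\pi\ell V}\frac{v^{k-1}e^{-v}}{(k-1)!}\dd v=2\frac{\varphi(q)}q\log V+O(\log kq).\]
By the symmetry $(Q,Q')\mapsto(-Q,-Q')$, the forms sharing the other root contribute the same amount. The forms $\pm Q_b$ have been counted twice, so we subtract $4\frac{\varphi(q)}q\log(qV)$. The terms in $\log V$ cancel.
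\end{proof}

\section{Proof of Proposition \ref{off}}

\subsection{First reductions}
Fix the parity of $k$. By \eqref{Sobolev} we may assume that $a$ does not depend on $k$. Split the sum according to the dyadic size $\Omega$ of $1+|m-x|/L+|m-n|/h$. The blocks with $\Omega>X^\eps$ are negligible by \eqref{trivial}. In the others we replace $(h,L)$ by $(\Omega h,\Omega L)$, and the factor $\Omega^{-A}$ absorbs any power of $\Omega$. So it suffices to prove the bound
\begin{equation}\label{goal}
\ll hL\big(Z^\eps(1+h^2/X)+\Lambda hL/X\big)
\end{equation}
for coefficients $|a|\le1$ supported on admissible $m,n\in\mathcal I_Z$ with $|m-x|\le L$ and $0<|m-n|\le h$. Now $h\le X^{3/5}$ and $hZ\le X^{9/10}$. For such a pair $mn$ is not a square, since otherwise $|m-n|\ge m/s(m)\ge X/(2Z)>h$.

Write $m=|d|r^2$, so that $r\le Z$. By \eqref{Shimura}, Deligne's bound and the Cauchy--Schwarz inequality, the square of our sum is
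\[\ll\sum_{r\le Z}r^{1+\eps}\sum_{v\mid r}\Big|\sum_{d,n}a_x(|d|r^2,n)\chi_d(v)c_g(|d|)c_g(n)\Big|^2.\]
Insert the weight $W(k/K)$, open the square, apply Lemma \ref{four} and integrate over $x$. This gives the upper bound
\begin{equation}\label{opened}
\frac LX\sum_{r\le Z}r^{1+\eps}\sum_{m,n,m',n'}\Big(|\mathcal M|+\frac1K\Big|\sum_kW\Big(\frac kK\Big)\mathcal E_k\Big|\Big).
\end{equation}
Here $m=|d|r^2$, $m'=|d'|r^2$ and $n,n'$ lie in $\mathcal I_Z$, with $|m-m'|\le2L$ and $0<|m-n|,|m'-n'|\le h$. Also $D=mn/r^2$ and $D'=m'n'/r^2$.

\subsection{Coinciding geodesics}
Let $Q,Q'$ be proportional, with contents $e,e'$. By symmetry we may assume that $e'\le e$. If $\chi_d(Q)\ne0$ then $(e,d)=1$, and so $e\mid s(n)$. Given $r$, $Q$ and $e'$, the product $m'n'$ is determined. Since $(m'+n')^2-4m'n'\le h^2$, this leaves $O(1+h^2/X)$ pairs $(m',n')$. By \eqref{class}, the forms of content $e$ have total length $2\sqrt De^{-1}L(1,\chi_{D/e^2})$, and $L(1,\chi_{D/e^2})\ll Z^\eps L(1,\chi_{4mn})$. Thus $\mathcal M$ contributes to \eqref{opened}
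\begin{equation}\label{Mbound}
\ll\frac LX\Big(1+\frac{h^2}X\Big)Z^\eps\sum_{r\le Z}r\sum_{0<|j|\le h}\ \sum_{r^2\mid m}L(1,\chi_{4m(m+j)}),
\end{equation}
where $m\in[X/2,4X]$ and $m(m+j)$ is not a square.

If $Z>X^{1/20}$, each $L$-value is $\ll\log X\ll Z^\eps$. Otherwise use \eqref{Burgess} to write it as $\sum_{\ell}\ell^{-1}\big(\frac{m(m+j)}\ell\big)+O(1)$, with $\ell\le X^{4/5}$ odd. This sum is non-negative when $m(m+j)$ is a square, so those $m$ may be restored. For odd $p\nmid j$ we have $\sum_{m\bmod p}\big(\frac{m(m+j)}p\big)=-1$. Splitting into complete sums, we bound the innermost sum in \eqref{Mbound} by
\[\ll\sum_{\ell\le X^{4/5}}\frac1\ell\Big(\ell+\frac X{r^2}\prod_{p\|\ell,\ p\nmid rj}\frac1p\Big)\ll\frac X{r^2}\cdot\frac{r|j|}{\varphi(r|j|)}.\]
In both cases \eqref{Mbound} is $\ll hLZ^\eps(1+h^2/X)$.

\subsection{Distinct geodesics}
Put $N:=mnm'n'$, $t_*:=r^2|t|$ and $\theta:=|t_*-\sqrt N|$. Then $t_*^2-N=r^4\Delta$ is a non-zero integer, so $\theta\gg X^{-2}$. Also $K^2\sigma^2\ge K^2\theta/\sqrt N\gg\theta$. Define
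\[E(\theta):=\log\big(2+(\theta+X^{-2})^{-1}\big)(1+\theta)^{-3}.\]
By Lemmas \ref{integral}(1) and \ref{pairs}, the terms $\mathcal E_k$ contribute $\ll LX^{-2}\Sigma$ to \eqref{opened}, where
\[\Sigma:=\sum_{r}\sum_{m,n,m',n'}\ \sum_{t\ge0,\ \Delta\ne0}(r^2\ff)^{1+\eps}\tau(|t_*^2-N|)E(\theta).\]
To obtain \eqref{goal} we must show that $\Sigma\ll XLh^2\Lambda$.

We first bound the terms with $\ff\ge F$, for any $F\ge1$. We have $\ff\mid s(D)$. Also $\ff\mid2n'$, because $\ff^2\mid|d'|n'$ and $d'$ is fundamental. As $r^2\le L$, there are $O(Lr^{-2}(1+h/\ff))$ pairs $(m',n')$ for given $m,n,\ff$. The sum of $\tau E$ over $t$ is $O(X^\eps)$. Moreover $s(D)\le2s(n)\gcd(n,m-n)$, which gives $\sum_{m,n}s(D)\ll hX^{1+\eps}$. So these terms contribute
\begin{equation}\label{tail}
\ll X^\eps L\sum_{m,n:\ s(D)\ge F}(h+s(D))\ll X^{1+\eps}Lh^2\Big(\frac1F+\frac1h\Big).
\end{equation}
Taking $F=1$ proves the claim with $\Lambda=X^\eps$.

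From now on let $h\ge X^{2/5}$, and put $z:=X^{1/100}$ and $F:=z^{1/6}$. Then \eqref{tail} is acceptable. So are the terms with $\ff<F$ and $r\ge F^2$, which give $\ll X^\eps F\sum_{r\ge F^2}XLh^2r^{-2}$, and the terms with $\ff<F$ and $\theta>X$. In what remains, $u:=r\ff$ satisfies $u^2\le z$ and $u^2\mid(mn,m'n',t_*)$, and $\Delta_*:=|t_*^2-N|$ lies in $[1,X^5]$.

Let $\mathfrak m$ be the measure giving mass $E(\theta)/(XLh^2)$ to each integer point $(m,n,m',n',t_*)$ with $m,m'\in[X/2,4X]$, $|m-m'|\le2L$ and $|m-n|,|m'-n'|\le h$. By the Cauchy--Schwarz inequality it suffices to prove
\begin{equation}\label{two}
\sum_{u^2\le z}u^{9/2}\,\mathfrak m\big(u^2\mid(mn,m'n',t_*)\big)\ll1,\qquad\int_{1\le\Delta_*\le X^5}\tau(\Delta_*)^2\dd\mathfrak m\ll(\log X)^4.
\end{equation}

\begin{lemma}\label{equi}
For $q\le z$, every class in $(\Z/q\Z)^5$ has $\mathfrak m$-measure $O(q^{-5})$.
\end{lemma}

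\begin{proof}
There are $O(XLh/q^3)$ choices of $m,n,m'$. Fix them, and write $n'=n_0+qv$ with $v$ in an interval of length $\asymp h/q$. The sum of $E(\theta)$ over $t_*\equiv t_0\pmod q$ is a $1$-periodic function of $\phi(v):=(\sqrt N-t_0)/q$, with mean $O(1/q)$ and total variation $O(\log X)$. We have $\phi'''\asymp q^2/X$. So \eqref{vdC} shows that the average of $e(j\phi(v))$ is $\ll q^{1/6}X^{-1/30}$ for $1\le j\le X^{1/30}$. By the Erd\H os--Tur\'an inequality, $\phi(v)$ has discrepancy $O(X^{-1/40})$ modulo $1$. By Koksma's inequality, the sum over $v$ and $t_*$ is $O(h/q^2)$.
\end{proof}

\noindent The congruence $mn\equiv0\pmod q$ has at most $q\tau(q)$ solutions. Hence the measure in the first part of \eqref{two} is $O(u^{\eps-6})$, and that part follows.

For the second part we use the method of Erd\H os \cite{Er}. Let $\rho(a)$ be the density of solutions of $t_*^2\equiv mnm'n'\pmod a$. It is multiplicative, with $\rho(p)=1/p$, and solving for $n'$ shows that $\rho(a)\le\tau(a)^3/a$. By Lemma \ref{equi}, $\mathfrak m(a\mid\Delta_*)\ll\rho(a)$ for $a\le z$. List the prime factors of $\Delta_*$ in increasing order, with multiplicity. Let $a$ be the longest initial product not exceeding $z$, and let $p$ be the next prime.

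If there is no next prime, or if $p>\sqrt z$, then $\tau(\Delta_*)\ll\tau(a)$. These points contribute $\ll\sum_{a\le z}\tau(a)^2\rho(a)\ll(\log X)^4$.

Otherwise $z^{1/(v+1)}<p\le z^{1/v}$ for an integer $v\ge2$. Then $a>\sqrt z$, the integer $a$ is $z^{1/v}$-smooth, and $\tau(\Delta_*)^2\le4^{500(v+1)}\tau(a)^2\ll e^{700v}\tau(a)^2$. Put $\alpha:=2000v/\log z$. If $\alpha\le1/4$, Rankin's trick bounds the contribution by
\[\ll e^{700v}z^{-\alpha/2}\prod_{p\le z^{1/v}}\big(1+4p^{\alpha-1}+O(p^{-3/2})\big)\ll e^{-300v}(\log X)^4,\]
which is summable over $v$. For all larger $v$ the integer $a$ is $e^{8000}$-smooth. Rankin's trick with exponent $1/4$ shows that those points have total measure $O(z^{-1/8})$, and on them we use $\tau(\Delta_*)\ll X^\eps$. This proves \eqref{two} and the proposition. \qed

\section{Proof of Proposition \ref{diag}}

\noindent Fix the parity of $k$. With $d$ odd and squarefree, put
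\[T_\ell(x,L):=\sum_{x<8d\le x+L}\chi_{(-1)^k8d}(\ell)-\frac{L\beta(\ell)}{2\pi^2}.\]
In this section $\|\cdot\|$ is the root mean square over $x\in[X,2X]$.

\begin{lemma}\label{characters}
For $K^\delta\le X\le K$ and $1\le L\le X$ we have $\sum_{\ell\le K^3}\ell^{-1}\|T_\ell(\cdot,L)\|^2\ll L^{4/3+\eps}\log K$.
\end{lemma}

\begin{proof}
Only odd $\ell$ contribute. Write $\ell=\ell_0r^2$ with $\ell_0$ squarefree.

Suppose first that $\ell_0\le XL^{-1/3}$. We use a mean value estimate of Davenport--Erd\H os type \cite{DE}. For $M>0$, consider the $\ell_0$-periodic function $v\mapsto\sum_{v<n\le v+M}(\frac n{\ell_0})-M1_{\ell_0=1}$. By Parseval's identity and the evaluation of Gauss sums, its mean square over a period is at most $\ell_0\sum_{j\ne0}(\pi j)^{-2}\sin^2(\pi jM/\ell_0)\le M$. Now insert
\[\mu(d)^21_{(d,2r)=1}=\sum_{a^2\mid d,\ (a,2r)=1}\mu(a)\sum_{b\mid(d,2r)}\mu(b),\]
and take $M=L/(8a^2b)$. When $\ell_0=1$, the terms $\mu(a)\mu(b)M$ add up to $L\beta(\ell)/(2\pi^2)$. So each pair $(a,b)$ contributes $\ll\sqrt L/a+\sqrt{L\ell_0/X}$ to $\|T_\ell\|$. We use this for $a\le L^{1/3}$.

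For larger $a$ we estimate trivially. The terms $M$ contribute $O(L^{2/3})$ in total. The number of multiples of $a^2$ in the interval has norm $\ll L/a^2+\sqrt L/a$, which we use for $a\le L$. By the Cauchy--Schwarz inequality, all $a>L$ together have squared norm $\ll L^2\sum_{s>L}\tau(s)^2s^{-2}\ll L^{1+\eps}$. Altogether $\|T_\ell\|\ll\tau(r)L^{2/3}$, which suffices.

Suppose next that $\ell_0>XL^{-1/3}$. If $L\ge X^{1/100}$, then \eqref{HB}, applied for each $r$ in dyadic ranges of $\ell_0$, gives the total $O(K^\eps L^{4/3})$. If $L<X^{1/100}$, extend the sum of the squared character sums to all $\ell\in(X^{0.99},K^3]$ and open the square. By \eqref{Burgess} the result is $\ll L\log K+L^2X^{-1/10}$.
\end{proof}

\noindent By \eqref{KZ} and \eqref{AFE}, we have $S_g(x,L)-LC_g=\sum_\ell\lambda_f(\ell)b_\ell/\sqrt\ell$ with
\[b_\ell=2\int_0^LV_k\Big(\frac\ell{x+v}\Big)\dd_vT_\ell(x,v)+\frac{\beta(\ell)}{\pi^2}\int_0^L\Big(V_k\Big(\frac\ell{x+v}\Big)-1_{\ell\le K^{3/2}}\Big)\dd v.\]
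The terms with $\ell>\max((KX)^{1+\eps},K^{3/2})$ are negligible. Put $M:=\min(KX,K^{3/2})$, so that $M\ge L^{3/2}$. Integration by parts and \eqref{V} give
\[|b_\ell|+K|\partial_kb_\ell|\ll|T_\ell(x,L)|+\frac1X\int_0^L|T_\ell(x,v)|\dd v+L\beta(\ell)\min\Big(1,\frac\ell M\Big).\]
Apply \eqref{Sobolev} and Lemmas \ref{sieve} and \ref{characters}. For $X\le K^{3/4}$ we obtain
\[\E_X|S_g(x,L)-LC_g|^2\ll L^{4/3+\eps}\log K+L^2M^{-1/2}.\]
For $X>K^{3/4}$ there is an extra factor $K^\eps$, which is harmless because then $L\ge H>K^{1/4}$. This proves the first claim.

For the second, fix a large $P$ and let $\Pi_g:=\prod_{2<p\le P}\big(1+\frac p{p+1}\sum_{j\ge1}\lambda_f(p^{2j})p^{-j}\big)$. In terms of the Satake parameter $\alpha_p$, which has modulus one,
\[\sum_{j\ge0}\frac{\lambda_f(p^{2j})}{p^j}=\frac{1+1/p}{|1-\alpha_p^2/p|^2}\ge\frac p{p+1}.\]
So every factor of $\Pi_g$ is at least $1-1/p$, and $\Pi_g\gg1/\log P$. When $\Pi_g$ is expanded, the terms with $\ell>K^{3/2}$ contribute $o(1)$ by Deligne's bound. Lemma \ref{sieve} then gives $\E|\pi^2C_g-\Pi_g|^2\ll1/P+o(1)$. Hence $C_g\gg1/\log P$ outside a set of measure $O((\log P)^2/P)+o(1)$. \qed

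\section{Proof of Theorems \ref{total} and \ref{heights}}

\noindent Take $\eta$ as in Proposition \ref{diag} and put $\mathcal G:=\{g\in\mathcal S_K:C_g\ge\eta\}$. In this section implied constants may depend on $\eta$. We show that the number of zeroes of $g_\psi(iy)$ with $y\ge Y$ obeys the bounds of Theorem \ref{heights} for $1/4\le Y\le\sqrt K(\log K)^{-3}$, outside a set of measure $20\kappa$. By Section 5 and \eqref{weights}, this proves both theorems.

\subsection{The lower bound}\label{lower}
Let $R$ be a large constant, $Z:=R$ and $L:=RH$, and suppose that $(\log K)^2\le H\le K^{1/4}$. We take $\xi=0$, so that $G$ is real-valued. Write $(G^\flat)^2=\mathcal D+\mathcal O$, where $\mathcal D$ collects the terms with $m=n$. For $x\in[X,2X-L]$, let $\langle\cdot\rangle$ be the mean over $u\in[x,x+L]$.

By \eqref{w}, $\mathcal D(x)\gg S_g(x,H)/H$. So Proposition \ref{diag} gives $\eta_1\in(0,1)$, independent of $R$, with
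\begin{equation}\label{input1}
\PP_X(\mathcal D(x)<\eta_1)\le2\kappa.
\end{equation}
Apply Proposition \ref{off} with $h=H$, first with length $H$ and $a=\psi(m)\psi(n)w_x(m)w_x(n)$, and then with length $L$ and $a=\psi(m)\psi(n)H^{-1}\int_x^{x+L}w_u(m)w_u(n)\dd u$. For large $K$ this gives
\begin{equation}\label{input2}
\E_X\mathcal O(x)^2\ll R^\eps,\qquad\E_X\langle\mathcal O\rangle^2\ll R^{\eps-1}.
\end{equation}
Lemma \ref{Bessel} gives $\E\langle G\rangle^2\ll1/R$. Put $\mathcal D_0:=\min(\mathcal D,\eta_1)$. By these estimates, \eqref{second} and Markov's inequality, outside a set of pairs $(g,x)$ of measure $4\kappa+O(R^{-1/3})$ we have
\[\langle\mathcal D_0\rangle\ge\frac{\eta_1}2,\qquad|\langle\mathcal O\rangle|\le\frac{\eta_1}4,\qquad\langle\mathcal O^2\rangle\le R^{1/2},\qquad|\langle G\rangle|+\langle|G^\sharp|\rangle\le R^{-1/3}.\]
The function $V:=\max(0,\mathcal D_0+\mathcal O)$ is at most $(G^\flat)^2$. H\"older's inequality therefore yields
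\[\langle|G^\flat|\rangle\ge\langle V\rangle^{3/2}\langle V^2\rangle^{-1/2}\gg R^{-1/4}.\]
For large $R$ it follows that $\langle|G|\rangle>|\langle G\rangle|$. Thus $G$ changes sign in $(x,x+L)\subset(X,2X)$, except on a set of $\PP_X$-measure $5\kappa$.

We use this for all $X=2^i\sqrt K(\log K)^2$, $i\ge0$, with $2X\le\min(K^{3/4},K/(13Y))$. There are $J\gg\log(\sqrt K/Y)$ such values, and all the corresponding heights exceed $Y$. Outside a set of forms of measure $10\kappa$, the successful $x$ make up at least half of $[X,2X]$ on average over these $X$. One sign change accounts for a set of $x$ of length at most $L$, and $X/L=\sqrt K/R$. So there are at least $J\sqrt K/(2R)$ distinct zeroes.

\subsection{The upper bound}
Let $\sqrt K\le X\le K$, and let $R$ run over the powers of two in $[2,10^{-4}\sqrt K]$. Zeroes are now counted with multiplicity. Let $\mathcal H_R=\mathcal H_R(g)$ be the set of $x\in[X,2X]$ for which $G(0,u)$ has more than $C_0R\min(R,H)$ zeroes in $[x,x+RH]$.

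\begin{lemma}\label{heavy}
If $C_0$ is large enough in terms of $\eta$, then
\[\PP_X(g\in\mathcal G,\ x\in\mathcal H_R)\ll p(R):=\frac1{R^{3/2}}+\frac1{(RH)^{1/2}}+\frac{\log K}{(RH)^{3/5}}+\frac XK\cdot\frac{(\log K)^2}{R^2}.\]
\end{lemma}

\begin{proof}
Put $L:=RH$, $y_0:=\nu/(4\pi x)$ and $\varrho:=R/H$. Let $U(\xi+iy):=|G(\xi,\nu/(4\pi y))|$, which is a constant multiple of $y^{\nu/2}|g_\psi(\xi+iy)|$. The points with $|\xi|\le\varrho/2$ and $u\in[x,x+L]$ correspond to points of the disc $|z-iy_0|\le\varrho$. We may discard sets of measure $O(p(R))$. So by Proposition \ref{diag} we may assume that $S_g(x,L)\ge\eta L/2$.

We first find a point $z_1$ in this disc with $U(z_1)\gg R^{-1/2}$. If $R>H$, choose $n=8d\in(x,x+L]$ with $c_g(n)^2\gg1$. Then $\int_{-1/2}^{1/2}|G(\xi,n)|^2\dd\xi\gg1/H$, which suffices.

If $R\le H$, put $h:=H/R$ and $Z:=\min(R^2,\sqrt L)$. Fix a smooth $\phi\ge0$ of integral one, supported in $[-\frac12,\frac12]$, and consider
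\[\frac hL\int_x^{x+L}\int_\R|G^\flat(\xi,u)|^2\phi(h\xi)\dd\xi\dd u.\]
The terms with $m=n$ give $\gg S_g(x,L)/L\gg1$. The others give $L^{-1}$ times a sum as in Proposition \ref{off}, with
\[a=\psi(m)\psi(n)\widehat\phi\Big(\frac{n-m}h\Big)\frac1H\int_x^{x+L}w_u(m)w_u(n)\dd u.\]
The hypotheses hold since $H\le\sqrt X$ and $hZ\le H^{3/2}$. So these terms have mean square $\ll R^{-2}(Z^\eps+\Lambda X/K)$. If $h<X^{2/5}$, then $X<(R^2K/X)^5$, and hence $\Lambda X/K\le R^{10\eps}$. In both cases the mean square is $O(p(R))$. By \eqref{second}, the same integral with $G^\sharp$ in place of $G^\flat$ has mean $O(1/Z)=O(p(R))$. After discarding another set of measure $O(p(R))$, the integral with $G$ is $\gg1$, and this provides $z_1$.

The disc $|z-iy_0|\le6\varrho$ corresponds to values $u\in[3X/4,3X]$. By \eqref{second} we may assume that the mean of $U^2$ over it is at most $e^{R^2}$. Apply Jensen's formula to $g_\psi$ on the circles about $z_1$ with radii between $4\varrho$ and $5\varrho$, and average over the radius. On these circles the mean of $\frac\nu2\log y$ differs from its value at $z_1$ by $O(\nu\varrho^2/y_0^2)=O(R^2)$. By concavity of the logarithm, $g_\psi$ has $O(R^2)$ zeroes in $|z-z_1|\le3\varrho$. For each zero $iy$ that we wish to count, this disc contains the translates $iy+j$ with $j\in\Z$, $|j|\le\varrho$. So the count is $\ll R^2/\max(1,\varrho)=R\min(R,H)$.
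\end{proof}

\noindent To each zero $u\in[3X/2,2X]$ attach the least $R=R(u)$ with $[u-RH,u]\not\subset\mathcal H_R$. If there is none, then $|\mathcal H_R|\gg X$ for the largest $R$. By Lemma \ref{heavy} this happens for a set of $g\in\mathcal G$ of measure $O(K^{-1/4})$, which we discard.

Cut $[3X/2,2X]$ into intervals of length $RH$. In one such interval, each zero with $R(u)=R$ lies in some $[x,x+RH]$ with $x\notin\mathcal H_R$, and two of these suffice to cover them all. So there are $O(R\min(R,H))$ such zeroes. If $R>2$, each of them has $[u-RH/2,u]\subset\mathcal H_{R/2}$, so only $O(|\mathcal H_{R/2}|/(RH))$ of the intervals contain one. The number of zeroes in $[3X/2,2X]$ is therefore
\[\ll\sqrt K\Big(1+\sum_R\min(R,H)\frac{|\mathcal H_R|}X\Big).\]
The mean of $|\mathcal H_R|/X$ over $\mathcal G$ is $\ll\min(1,p(R))$. Summing over $R$, the mean of the last display is
\begin{equation}\label{dyadic}
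\ll\sqrt K\Big(1+H^{-1/5}\log K+\sqrt{X/K}\log K\Big).
\end{equation}
Put $X_0:=\sqrt K(\log K)^{5/6}$. Heights $y\ge Y$ correspond to $u\le K/(6Y)$, so we sum \eqref{dyadic} over $X=(4/3)^iX_0\le K/(9Y)$. Since $Y^{-1/2}\log K\ll\log(\sqrt K/Y)$, the sum is $\ll\sqrt K\log(\sqrt K/Y)+X_0$. Markov's inequality now gives the required bound for the zeroes with $u\ge3X_0/2$, outside a further set of measure $\kappa$.

It remains to treat $u<3X_0/2$. By Proposition \ref{diag} with $X=L=2X_0$, all $g\in\mathcal G$ outside a set of measure $o(1)$ have $|c_g(n)|\gg1$ for some $n=8d\in[2X_0,6X_0]$. Let $y_1:=\nu/(4\pi n)$ and $M(y):=\max_\xi|g_\psi(\xi+iy)|$. Then $M(y_1)\gg(n/e)^{\nu/2}$, while \eqref{trivial} and \eqref{G} give $M(y_1-1)\ll K^2(\nu/(4\pi e(y_1-1)))^{\nu/2}$. Hence $\log(M(y_1-1)/M(y_1))\ll X_0$. Regard $g_\psi$ as a function of $q=e(z)$, and divide it by the Blaschke factors for the disc $|q|\le e^{-2\pi(y_1-1)}$ at its zeroes in $|q|\le e^{-2\pi y_1}$. Each factor has modulus at most $1/2$ on the smaller disc, so there are $O(X_0)$ such zeroes. \qed

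\section{Proof of Theorem \ref{single}}

\noindent The estimates of Section 5 and Lemma \ref{Bessel} hold in each weight. So it suffices to prove \eqref{input1} and \eqref{input2} for $\E_X^{(k)}$ and $\gg\log K$ dyadic values of $X$. Section \ref{lower} and \eqref{weights} then finish the proof. Fix the parity of $k$.

\begin{lemma}\label{meansquare}
If $T:=\sqrt{DD'}\le K^2$, then $\sum_{k\sim K}|\mathcal E_k|^2\ll K^\eps(1+T/K)$.
\end{lemma}

\begin{proof}
Since $\ff^4\mid\Delta$, we have $\ff^2\le\sigma T$, and Lemma \ref{pairs} gives $h(D,D',t)\ll\ff|\Delta|^\eps$. For $|t|>T$ we have $K\sigma\ge(|t|-T)^{1/2}$. By Lemma \ref{integral}(2), these terms contribute $O(K^{\eps-1/2})$ to each $\mathcal E_k$.

For $|t|<T$ the angles $\theta=\arccos(t/T)$ are $1/T$-spaced. Use Lemma \ref{integral}(3), treating the two signs separately. Minkowski's inequality in $w$ and the classical large sieve \cite[Theorem 7.7]{IK}, in dual form, bound the sum of squares by
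\[\ll\frac{K+T}T\Big(\int_0^\infty\frac{\mathrm dw}{\sqrt w(1+w)^K}\Big)^2\sum_{|t|<T}\frac{h(D,D',t)^2}\sigma\ll K^\eps\frac{K+T}{KT}\sum_{|t|<T}\frac{\ff^2}\sigma.\]
There are $O(K^\eps)$ possible values of $\ff$, and for each of them $t$ runs over multiples of $\ff^2$. The two extreme multiples contribute $O(T)$, because $\ff^2\le\sigma T$. So do all the others together, because $\sigma^2\ge(T-|t|)/T$.
\end{proof}

\noindent Put $\delta:=\min(\vartheta/18,1/100)$, and let $X$ run over the powers of two with $K^{\delta/2}\le H\le K^\delta$. Let $\mathcal T_X$ be the set of quadruples $(m,n,m',n')$ of admissible integers in $[X/2,4X]$, of diameter at most $K^{2\delta}$, for which either both $mn$ and $m'n'$ are non-squares, or all four entries equal the same $8d$ with $d$ odd and squarefree. Each quadruple has its term $\mathcal E_k$, formed with the fundamental parts of $(-1)^km$ and $(-1)^km'$. As $\#\mathcal T_X\ll XK^{6\delta}$, Lemma \ref{meansquare} gives
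\[\sum_{k\sim K}\Big(\frac1X\sum_{\mathcal T_X}|\mathcal E_k|\Big)^2\ll K^{15\delta}.\]
Hence all but $O(K^{18\delta})$ weights satisfy, for each of our $X$,
\begin{equation}\label{good}
\sum_{\mathcal T_X}|\mathcal E_k|\le XK^{-\delta}.
\end{equation}
Fix such a weight. Repeat Section 7 without the sum over $k$, for $Z=R$ and $h,L\le RH$. The treatment of $\mathcal M$ is unchanged. By \eqref{good}, the terms $\mathcal E_k$ contribute $O(R^2LK^{-\delta})$ to \eqref{opened}. This proves \eqref{input2}.

For \eqref{input1}, let $m,n\in[X,3X]$ be of the form $8d$ with $d$ odd and squarefree. Put $N_0:=K^{9/20}$ and
\[A_g(m):=2\sum_{\ell\le N_0}\frac{\lambda_f(\ell)\chi_{(-1)^km}(\ell)}{\sqrt\ell}.\]
By \eqref{Petersson}--\eqref{V}, both $\E^{(k)}c_g(m)^2A_g(n)$ and $\E^{(k)}A_g(m)A_g(n)$ equal $4\sum_{\ell\le N_0}\chi_{mn}(\ell)/\ell+O(1/K)$. If $m\ne n$, the forms of discriminant $mn$ with non-zero genus character are exactly the primitive ones. So Lemma \ref{four} and \eqref{class} give $\E^{(k)}c_g(m)^2c_g(n)^2=4L(1,\chi_{mn})+\mathcal E_k$, where $\mathcal E_k$ belongs to the quadruple $(m,n,m,n)$. Using \eqref{Burgess}, and the second part of Lemma \ref{four} when $m=n$, we get
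\[\E^{(k)}\big(c_g(m)^2-A_g(m)\big)\big(c_g(n)^2-A_g(n)\big)\ll|\mathcal E_k|+K^{-1/40}+1_{m=n}\log K.\]
By \eqref{good}, $S_g(x,H)/H$ therefore differs from $H^{-1}\sum_{x<m\le x+H}A_g(m)$ by $o(1)$ in mean square. By \eqref{Petersson} and Lemma \ref{characters}, the latter differs by $o(1)$ in mean square from $C_g':=\pi^{-2}\sum_{\ell\le N_0}\lambda_f(\ell)\beta(\ell)/\sqrt\ell$. The last paragraph of Section 8, with \eqref{Petersson} in place of Lemma \ref{sieve}, gives $\PP^{(k)}(C_g'<\eta)<\kappa$ for a suitable $\eta>0$. This proves \eqref{input1}. \qed

\section{Proof of Theorem \ref{half}}

\noindent Call $n$ \emph{large} if $|c_g(n)|\ge1/\log K$. We claim that for all but $o(K^2)$ forms, every interval $[x_0,x_0+x_0/\log K]$ with $K^{\delta/2}\le x_0\le\sqrt K$ contains a large $n$. Suppose that this fails for some $x_0\in[X,3X/2]$, and put $L:=X/(2\log K)$. Then $S_g(x,L)=o(L)$ for all $x\in[x_0,x_0+L]$. By Proposition \ref{diag}, the forms in $\mathcal G$ with this property have measure $O(L^{-3/5}(\log K)^2)$. Sum over $X=(3/2)^iK^{\delta/2}$, let $\kappa\to0$ and use \eqref{weights}. The claim follows.

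Take such a form and write it as $F(q)=\sum a_nq^n$ with $q=e(z)$. Let $N=(1+o(1))\nu/(4\pi Y)$ be large in the above sense, and put $r:=e^{-\nu/(2N)}$. Since $Y^2\ge K\log K$ and $\nu\le2K$, we have $\nu/N^2\ge(8\pi^2+o(1))\log K$. Convexity gives $\Phi(1+j/N)\ge(1+o(1))|j|/(2N^2)$ for integers $j>-N$. Hence $w_N(N+j)\le K^{-19|j|}$, and by \eqref{trivial}
\begin{equation}\label{dominant}
|a_{N+j}|r^{N+j}\le K^{-18|j|}|a_N|r^N.
\end{equation}
By Rouch\'e's theorem, $F$ has exactly $N$ zeroes in $|q|\le r$. Its order at $q=0$ is at most $2K^{\delta/2}=o(N)$. We may choose $N$ on either side of $\nu/(4\pi Y)$, so the first assertion follows.

For the real zeroes, take $N\ge\nu/(4\pi Y)$ and follow Laguerre's proof of Descartes' rule. Let $V^\pm$ be the number of sign changes of $((\pm1)^na_n)_{n\le N}$, ignoring zero terms. Mark each sign change by a half-integer $\theta_i<N$, and apply $\prod_i(q\frac{\mathrm d}{\mathrm dq}-\theta_i)$ to $F(\pm q)$. By Rolle's theorem, this lowers the number of zeroes in $(0,r]$ by at most $V^\pm$. In the new series, the non-zero coefficients with $n\le N$ all have the same sign. For $j\ge1$ we have
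\[\prod_i\frac{N+j-\theta_i}{N-\theta_i}\le e^{j(3+\log N)}\le K^j.\]
So by \eqref{dominant}, the term of index $N$ exceeds the sum of all later terms in absolute value on $(0,r]$. The new series thus has no zero there, and $N_1^*(g;Y)+N_2^*(g;Y)\le V^++V^-$.

Finally, let $n<n'$ be consecutive indices with non-zero coefficients. If $n'-n$ is odd, they contribute exactly $1$ to $V^++V^-$. If $n'-n$ is even, they contribute at most $2$; but then $4\mid n'-n$, so $(n,n']$ contains at least two admissible integers. Therefore $V^++V^-$ is at most the number of admissible integers up to $N$, which is at most $N/2+1$. \qed

\end{document}
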